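\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\let\div\relax
\DeclareMathOperator\div{div}
\DeclareMathOperator\curl{curl}
\newcommand\dd{\partial}
\newcommand\grad{\nabla}
\newcommand\Rd{{\mathbb R^d}}
\newcommand\Td{{\mathbb T^d}}
\newcommand\PP{\mathbb P}
\newcommand\St{\mathsf A}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Eventual regularity in high dimensions]{Eventual regularity for the high-dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Leray solutions of the incompressible Navier-Stokes equations in dimensions $d\geq5$ are smooth after time $C\|u_0\|_{L^2}^{4/(d-2)}$, extending the theorems of Leray and Kato for $d=3,4$. This holds in the whole space, on the torus, and with no-slip conditions in the half-space and in smooth bounded or exterior domains. We also prove eventual regularity for the hypodissipative equations with every exponent $\alpha>0$, previously known in three dimensions for $\alpha\geq5/6$, and for three-dimensional Hall-magnetohydrodynamics. The proofs resemble Palasek's propagation of concentrations from fine to coarse scales \cite{pal}, in a setting where no critical norm is bounded.
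\end{abstract}

\maketitle

\section{Introduction}

Our subject is the large time regularity of finite energy solutions of the Navier-Stokes equations
\begin{equation}\label{ns}
\dd_tu+\St u+\PP\div(u\otimes u)=0,\qquad u(0)=u_0,
\end{equation}
in dimension $d\geq3$. Here $\PP$ is the Helmholtz-Leray projection and $\St=-\PP\Delta$ is the Stokes operator with no-slip boundary conditions. We call the spatial domain $\Omega$ \emph{standard} if it is $\Rd$, a half-space, or a bounded or exterior domain with smooth boundary. By a \emph{Leray solution} we mean a weak solution which obeys the strong energy inequality
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_s^t\|\grad u\|_2^2\,dt'\leq\|u(s)\|_2^2\qquad\text{for all }t\geq s,
\end{equation}
for $s=0$ and for almost every $s>0$. Precise definitions are in Section \ref{prelim}.

Leray \cite{leray} proved that in $\mathbb R^3$ such a solution can be singular only on a null set of times, and that it is smooth for all $t>C\|u_0\|_2^4$. The second statement is known as eventual regularity. It was extended to $\mathbb R^4$ by Kato \cite{kato}, and to domains of dimension three or four by many authors; see \cite{heywood,giga,ms}. These proofs use \eqref{energy} to find a time at which $\|\grad u\|_2$ is small, and restart a strong solution from there. This is possible because $\dot H^1$ is subcritical when $d=3$ and critical when $d=4$, relative to the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$.

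When $d\geq5$, every quantity in \eqref{energy} is supercritical, even at a fixed time. The decay of the energy is well understood in all dimensions \cite{masuda,schonbek,wiegner}. However, a field of very small energy may still have very strong concentrations at fine scales. To our knowledge it has remained open whether Leray solutions in these dimensions ever become regular, and even whether the blowup time of a smooth solution can be bounded in terms of its energy. We answer both questions.

\begin{thm}\label{main}
Let $d\geq3$ and let $\Omega\subset\Rd$ be a standard domain. There is a constant $C=C(\Omega)$ such that every Leray solution of \eqref{ns} satisfies
\begin{equation}\label{mainbound}
\|u(t)\|_\infty\leq Ct^{-\frac d4}\|u_0\|_2\qquad\text{for }t>C\|u_0\|_2^{\frac4{d-2}},
\end{equation}
and is smooth at these times. Moreover, for every $u_0\in L^2_\sigma(\Omega)$ there is a global weak solution which obeys \eqref{energy} with $s=0$ and has the same properties.
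\end{thm}

On bounded domains, global Leray solutions exist in every dimension. On unbounded domains with $d\geq5$, we do not know whether the usual constructions preserve \eqref{energy} for $s>0$, and this is the reason for the last sentence of the theorem.

The same obstruction is present in three dimensions when the dissipation is weakened. Consider
\begin{equation}\label{frac}
\dd_tu+(-\Delta)^\alpha u+\PP\div(u\otimes u)=0.
\end{equation}
The dissipation norm $\dot H^\alpha$ is supercritical precisely when $\alpha<\frac{d+2}6$. Accordingly, Jiu and Wang \cite{jw} proved eventual regularity in $\mathbb R^3$ for $\frac56\leq\alpha<\frac54$. For $\alpha<\frac13$, convex integration produces infinitely many Leray solutions from the same data \cite{cdd,derosa}. Eventual regularity under arbitrarily weak dissipation is known for the surface quasi-geostrophic equation \cite{silvestre,dabkowski,kiselev}, but the proofs rest on a maximum principle that \eqref{frac} lacks. We show that the energy inequality is enough.

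\begin{thm}\label{fracthm}
Let $d\geq2$ and $0<\alpha<\frac{d+2}4$. There is a constant $C=C(d,\alpha)$ such that every Leray solution of \eqref{frac} on $\Rd$ or $\Td$ is smooth for $t>C\|u_0\|_2^{4\alpha/(d+2-4\alpha)}$. At these times,
\[
\|\grad^ku(t)\|_2\leq C(d,\alpha,k)\,t^{-\frac k{2\alpha}}\|u_0\|_2\qquad\text{for all }k\geq0.
\]
The same holds for every weak solution obtained as a limit of the Fourier truncations of \eqref{frac}.
\end{thm}

The case $\alpha=1$ is the periodic version of Theorem \ref{main}. Another three-dimensional example is the Hall-MHD system for divergence-free fields $u$ and $B$,
\begin{equation}\label{hall}
\begin{aligned}
&\dd_tu-\Delta u+\PP\div(u\otimes u-B\otimes B)=0,\\
&\dd_tB-\Delta B+\div(u\otimes B-B\otimes u)+\curl\div(B\otimes B)=0.
\end{aligned}
\end{equation}
Global weak solutions were constructed in \cite{adfl,cdl}. The critical Sobolev space for the Hall term is $\dot H^{3/2}$, so Leray's argument again fails, and we are not aware of an earlier proof of eventual regularity.

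\begin{thm}\label{hallthm}
There is an absolute constant $C$ such that every Leray solution $W=(u,B)$ of \eqref{hall} on $\mathbb R^3$ or $\mathbb T^3$ is smooth for $t>C(\|W_0\|_2^4+\|W_0\|_2^{4/3})$. At these times $\|\grad^kW(t)\|_2\leq C(k)t^{-k/2}\|W_0\|_2$ for all $k\geq0$. The same holds for limits of the Fourier truncations of \eqref{hall}.
\end{thm}

Our method also gives information before the time of eventual regularity. Call $s$ a \emph{good time} if \eqref{energy} holds for that $s$. Call $T_*$ a \emph{singular time} if $u$ is unbounded on every time neighborhood of $T_*$.

\begin{thm}\label{epochs}
Let $u$ be a Leray solution of \eqref{ns} in a standard domain $\Omega\subset\Rd$, $d\geq3$. The following hold with constants $c,C>0$ depending only on $\Omega$.
\begin{enumerate}[(i)]
\item If $T_*$ is a singular time, then for almost every $t<T_*$ and all $2\leq p\leq d$,
\[
\|u(t)\|_p\geq c(T_*-t)^{\frac d{2p}-\frac12},\qquad\|\grad u(t)\|_2\geq c(T_*-t)^{\frac d4-1}.
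\]
\item If $t_0$ is a good time and $\|u(t_0)\|_d\leq A$, then for every $R>0$ there is an $r\in[e^{-CA^d}R,R]$ such that $|u|\leq r^{-1}$ on $[t_0+r^2/2,t_0+r^2]\times\Omega$.
\end{enumerate}
\end{thm}

Part (i) continues Leray's lower bounds for the subcritical norms into the supercritical range. Part (ii) provides quantitative epochs of regularity in every dimension from a critical bound at a single time. Such epochs, with polynomial length in $A$, are an ingredient of Tao's quantitative theory in three dimensions \cite{tao}. Their absence in higher dimensions is the main obstacle in \cite{pal}, and their existence is recorded as unknown in \cite[Section 1.3]{bmt}.

\begin{remark}
On $\Rd$ the powers of $\|u_0\|_2$ in Theorems \ref{main} and \ref{fracthm} are dictated by scaling. They cannot be changed unless no Leray solution has a singular time. We do not prove the other half of Leray's structure theorem: for $d\geq5$ we do not know whether the singular times have measure zero.
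\end{remark}

Let us describe the proofs. They resemble Palasek's substitute for Leray's theory in high dimensions \cite[Proposition 3.2 and Lemma 3.3]{pal}, which is a quantitative form of an argument of Dong and Du \cite{dongdu}. There the solution is split at a large frequency. The high frequencies are controlled by the energy and the low ones by Bernstein's inequality, so that no Sobolev embedding restricts the dimension. Iteration shows that a concentration at a fine scale requires one at every coarser scale. This is done in parabolic cylinders, and a bound in $L_t^\infty L_x^d$ is needed to control the energy that enters through their sides.

We localize only in time and frequency, and we find that the critical bound is then unnecessary. The energy above frequency $N$ is dissipated at rate $N^{2\alpha}$. It can be replenished only at a rate given by the strain of the frequencies below $N$, however rough the solution is above $N$. Once the lower frequencies are under control, it therefore takes a time of roughly $N^{-2\alpha}$ to gain control of the next block. These times are summable, so the regular range of frequencies becomes infinite in finite time. The flux estimate that we use is of the type introduced in \cite{cet,ccfs}. Recursive inequalities for the tails of the energy were used for a different purpose in \cite{bmr}.

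A second difficulty arises at a boundary. Even a smooth solution has only a limited rate of decay in the spectrum of $\St$, and in high dimensions this rate is too slow to close the iteration. We therefore measure the distance from $u$ to a strong solution $v$, and we continuously transfer the low frequencies of $u-v$ into $v$. The transfer is the feedback term of Azouani, Olson, and Titi \cite{aot}, which Biswas and Price \cite{bp} used to track three-dimensional Leray solutions as $t\to\infty$. We let its frequency threshold diverge at a prescribed time, as in the control theory of the heat equation \cite{lr,cn}. At that time $u$ and $v$ coincide. See \cite{abp} for another use of weak-strong stability to prove regularity, in three dimensions.

Section \ref{prelim} fixes the notions of solution and recalls the linear estimates. Section \ref{tools} contains the iteration in frequency. Section \ref{decomposition} constructs the decomposition used on domains, and Section \ref{mainprop} derives the backward propagation of concentrations from it. The theorems are proved in Section \ref{proofs}.

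\section{Preliminaries}\label{prelim}

\subsection{Notation}

We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $d$, $\alpha$, and $\Omega$. A subscript indicates further dependence. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$ and the $L^2$ pairing is $\langle\cdot,\cdot\rangle$. We set $(v\otimes f)_{ij}=v_if_j$ and take the divergence in the first index, so that $\div(v\otimes f)=v\cdot\grad f$ when $\div v=0$.

On a standard domain, $L_\sigma^p$ and $V$ denote the closures of the divergence-free test fields in $L^p$ and $H^1$. We put $S(t)=e^{-t\St}$ and
\[
b(f,g,\phi)=\int_\Omega(f\cdot\grad g)\cdot\phi\,dx,
\]
and we fix the exponent $q=4d$. By the H\"older and Gagliardo-Nirenberg inequalities, for $f,g\in V$,
\begin{equation}\label{trilinear}
|b(f,g,\phi)|\lesssim\|f\|_2^{\frac34}\|\grad f\|_2^{\frac14}\|\grad g\|_2\|\phi\|_q.
\end{equation}
Approximating $f$ by test fields shows that $b(f,g,g)=0$ for $f\in V$ and $g\in V\cap L^q$.

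\subsection{The Stokes semigroup}

On a standard domain, $\PP$ is bounded on $L^p$ for $1<p<\infty$, and $S(t)$ is an analytic semigroup on $L^p_\sigma$. For all $t>0$ and $f\in L^{p_1}_\sigma$ with $1<p_1<\infty$,
\begin{align}
\|S(t)f\|_{p_2}&\lesssim_{p_1,p_2}t^{-\frac d2(\frac1{p_1}-\frac1{p_2})}\|f\|_{p_1},&&p_1\leq p_2\leq\infty,\label{semigroup}\\
\|\grad S(t)f\|_{p_2}&\lesssim_{p_1,p_2}t^{-\frac12-\frac d2(\frac1{p_1}-\frac1{p_2})}\|f\|_{p_1},&&p_1\leq p_2\leq d.\label{gradient}
\end{align}
See \cite{giga} for bounded domains, \cite{ukai} for the half-space, and \cite{iwashita,maso} for exterior domains. All these constants are unchanged when $\Omega$ is dilated. The dual form of \eqref{gradient}, with $p_1=p'$ and $\frac1{p_2}=\frac1{p'}-\frac1q$, gives
\begin{equation}\label{bilinear}
\|S(t)\PP\div(f\otimes g)\|_p\lesssim t^{-\frac58}\|f\|_q\|g\|_p\qquad\text{for }p=2,q.
\end{equation}
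Composing with \eqref{semigroup}, we also have
\begin{equation}\label{bilinearinfty}
\|S(t)\PP\div(f\otimes g)\|_\infty\lesssim t^{-\frac34}\|f\|_q\|g\|_q.
\end{equation}

\subsection{Leray solutions}\label{solutions}

On a standard domain we treat \eqref{ns} together with its regularization
\begin{equation}\label{reg}
\dd_tu+\St u+\PP\div(Ju\otimes u)=0,\qquad J=S(\eta),\quad\eta\geq0.
\end{equation}
The case $\eta=0$ is \eqref{ns}. No constant below depends on $\eta$.

We use the class of weak solutions from \cite{lions,masuda}. A \emph{weak solution} on $[0,T)$, where $T\leq\infty$, is a bounded, weakly continuous map $u:[0,T)\to L^2_\sigma$, locally square integrable in time with values in $V$, such that
\begin{equation}\label{weak}
\langle u(t),\phi(t)\rangle-\langle u(s),\phi(s)\rangle=\int_s^t\Big(\langle u,\dd_t\phi\rangle-\langle\grad u,\grad\phi\rangle-b(Ju,u,\phi)\Big)dt'
\end{equation}
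for all $0\leq s<t<T$ and $\phi\in C^1([s,t];V\cap L^d)$. It is a \emph{Leray solution} if $0$ and almost every $s\in(0,T)$ are good times. All statements about $u$ refer to times less than $T$, except that $T$ itself may be a singular time.

We use two classical facts. First, a weak solution of \eqref{ns} that is bounded on $I\times\Omega$, with $I$ an open interval, is smooth on $I\times\overline\Omega$. This is the simplest case of the Prodi-Serrin-Ladyzhenskaya theorem; see \cite{giga}. Second, for $\eta>0$ and $u_0\in L^2_\sigma$, equation \eqref{reg} has a global solution that satisfies \eqref{energy} with equality. Along a sequence $\eta\to0$, these solutions converge weakly in $L^2$ at each time to a weak solution of \eqref{ns} which obeys \eqref{energy} with $s=0$. This is Leray's construction.

For \eqref{frac} and \eqref{hall} on $\Rd$ or $\Td=(\mathbb R/2\pi\mathbb Z)^d$, we use a common notation. For \eqref{frac} we put $W=u$ and $h=0$. For \eqref{hall} we put $W=(u,B)$, $h=1$, $\alpha=1$, and $d=3$. A weak solution is a bounded, weakly continuous, divergence-free map $W:[0,T)\to L^2$ with $(-\Delta)^{\alpha/2}W\in L^2_{t,x}$, which solves the equation in $H^{-m}$ for some large $m$. This makes sense because the quadratic terms are derivatives of $L^1$ functions. Good times and Leray solutions are defined by
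\begin{equation}\label{energyW}
\|W(t)\|_2^2+2\int_s^t\|(-\Delta)^{\frac\alpha2}W\|_2^2\,dt'\leq\|W(s)\|_2^2.
\end{equation}

The \emph{Fourier truncation} at frequency $R$ is the system obtained by applying the projection onto $\{|\xi|\leq R\}$ to the data and to the nonlinearity. Its solution is global, has frequency support in $\{|\xi|\leq R\}$, and satisfies \eqref{energyW} with equality. Along a sequence $R\to\infty$, these solutions converge weakly at each time to a weak solution, which on $\Td$ is a Leray solution.

\subsection{A Gronwall inequality}

Since the energy inequality is available only from almost every starting time, we record the form of Gronwall's lemma that we need.

\begin{lem}\label{gronwall}
Let $F,\mu,g\geq0$ be bounded and measurable on $[s,t]$. Suppose that
\[
F(t_2)+\int_{t_1}^{t_2}\mu F\leq F(t_1)+\int_{t_1}^{t_2}g\qquad\text{for all }t_2\in[t_1,t],
\]
for $t_1=s$ and for almost every $t_1\in(s,t)$. Then, with $\kappa(\tau)=\exp\int_s^\tau\mu$,
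\[
\kappa(t)F(t)\leq F(s)+\int_s^t\kappa g.
\]
\end{lem}

\begin{proof}
Let $I(\tau)=\int_s^\tau(\mu F-g)$ and $H=F+I$. By hypothesis, $H(t)\leq F(s)$ and $H(t)\leq H(\tau)$ for almost every $\tau$. Since $(\kappa I)'=\kappa'H-\kappa g$ and $\kappa'\geq0$,
\[
\kappa(t)F(t)=\kappa(t)H(t)-\int_s^t\kappa'H+\int_s^t\kappa g\leq H(t)+\int_s^t\kappa g.\qedhere
\]
\end{proof}

\section{Tools for controlling frequency concentrations}\label{tools}

In this section the domain is $\Rd$ or $\Td$. We normalize the Fourier transform to be unitary. On $\Td$, integrals in $\xi$ are sums over $\mathbb Z^d$. For $N>0$ define
\[
E_N(f)=\int_{|\xi|\geq N}|\hat f|^2d\xi,\qquad G_N(f)=\int_{|\xi|<N}|\xi||\hat f|\,d\xi.
\]
Thus $E_N$ is the energy above frequency $N$, and $G_N$ bounds the strain below it.

Fix a smooth radial function $\varphi$ with $0\leq\varphi\leq1$, equal to $1$ for $|\xi|\leq\frac12$ and to $0$ for $|\xi|\geq1$. Let $\Phi_N$ be the Fourier multiplier with symbol $\varphi(\xi/N)$.

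\subsection{The energy flux}

The flux through frequency $N$ is made up of the terms
\[
\mathcal T_N(v,f)=-\langle\div(v\otimes f),\Phi_Nf\rangle,\qquad\mathcal H_N(B)=-\langle\div(B\otimes B),\curl\Phi_NB\rangle.
\]
The point of the next lemma is that the high frequencies enter only through their energy.

\begin{lem}\label{flux}
Let $v,f,B\in L^2$ be vector fields with $\div v=\div B=0$, and let $Z=(v,f)$. Then
\[
|\mathcal T_N(v,f)|\lesssim G_N(Z)E_{N/4}(Z),
\]
and, when $d=3$,
\[
|\mathcal H_N(B)|\lesssim NG_N(B)E_{N/4}(B).
\]
\end{lem}

\begin{proof}
Let $\Gamma=\{\xi_1+\xi_2+\xi_3=0\}$ and $\varphi_i=\varphi(\xi_i/N)$. Up to a constant factor,
\begin{equation}\label{Tfourier}
\mathcal T_N(v,f)=\int_\Gamma\big(\hat v(\xi_1)\cdot\xi_3\big)\big(\hat f(\xi_2)\cdot\hat f(\xi_3)\big)\varphi_3.
\end{equation}
Likewise $\mathcal H_N(B)$ is an integral over $\Gamma$ whose integrand is $O(|\xi_3|^2\varphi_3\prod_i|\hat B(\xi_i)|)$. Both integrals converge absolutely by Young's inequality, with the factor depending on $\xi_3$ placed in $L^1$ and the other two in $L^2$.

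If some $|\xi_i|$ exceeds $4N$ and $\varphi_3\neq0$, then $|\xi_1|,|\xi_2|>3N$. By the same use of Young's inequality, this part of each integral obeys the claimed bound. What remains is the same trilinear form evaluated on the restrictions of the fields to $|\xi|\leq4N$. We may therefore assume that all frequencies are at most $4N$.

Put $\omega=\curl B$. Since $\div(B\otimes B)=\omega\times B+\grad|B|^2/2$, we have, up to a constant factor,
\begin{equation}\label{Hfourier}
\mathcal H_N(B)=\int_\Gamma\det\big(\hat\omega(\xi_2),\hat B(\xi_1),\hat\omega(\xi_3)\big)\varphi_3.
\end{equation}
Incompressibility gives $\hat v(\xi_1)\cdot\xi_3=-\hat v(\xi_1)\cdot\xi_2$ on $\Gamma$. Hence, in both \eqref{Tfourier} and \eqref{Hfourier}, the factor in front of $\varphi_3$ is odd under the exchange of $\xi_2$ and $\xi_3$. So we may replace $\varphi_3$ by $(\varphi_3-\varphi_2)/2$.

Where $\varphi_3\neq\varphi_2$, we have $\min(|\xi_2|,|\xi_3|)<N$ and $\max(|\xi_2|,|\xi_3|)\geq N/2$. Thus the smallest of the three frequencies is less than $N$. By the triangle inequality, the other two are at least $N/4$. As $\varphi$ is even and Lipschitz, $|\varphi_3-\varphi_2|\lesssim\min(1,|\xi_1|/N)$, and so
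\[
\min(|\xi_2|,|\xi_3|)\,|\varphi_3-\varphi_2|\lesssim\min_i|\xi_i|.
\]
Now use $|\hat v(\xi_1)\cdot\xi_3|\leq|\hat v(\xi_1)|\min(|\xi_2|,|\xi_3|)$ and $|\xi_2||\xi_3|\leq4N\min(|\xi_2|,|\xi_3|)$. The two symmetrized integrands are bounded by constant multiples of
\[
\min_i|\xi_i|\,\prod_i|\hat Z(\xi_i)|\qquad\text{and}\qquad N\min_i|\xi_i|\,\prod_i|\hat B(\xi_i)|,
\]
respectively. We finish by Young's inequality, placing the factor with the smallest frequency in $L^1$.
\end{proof}

\subsection{Propagation between scales}

For the rest of this section, $W$ is a Leray solution of \eqref{frac} or \eqref{hall}, or the solution of one of their Fourier truncations.

\begin{prop}\label{nested}
There are $\epsilon,C_1>0$, depending only on $d$ and $\alpha$, with the following property. If $\|W(0)\|_2\leq M$ and $N_0>0$ satisfies
\begin{equation}\label{small}
(1+hN_0)N_0^{1+\frac d2-2\alpha}M\leq\epsilon,
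\end{equation}
then for all $t\geq C_1N_0^{-2\alpha}$ and all integers $j\geq0$,
\[
E_{4^jN_0}(W(t))\leq2^{-\alpha j^2}M^2.
\]
\end{prop}

This will follow by iterating the next lemma. Read in the contrapositive, the lemma says that a concentration of energy above frequency $N$ must be preceded either by a larger one above $N/4$ or by a large strain below $N$.

\begin{lem}\label{step}
Let $N>0$, $t_*\geq0$, and $\mu=2(N/2)^{2\alpha}$. Suppose that $G_N(W(t))\leq G$ and $E_{N/4}(W(t))\leq E$ for all $t\geq t_*$. Then, for all $t>t_*$,
\[
E_N(W(t))\leq\Big(e^{-\mu(t-t_*)}+C(1+hN)\frac G\mu\Big)E,
\]
where $C$ depends only on $d$.
\end{lem}

\begin{proof}
Let $F(t)=\|W(t)\|_2^2-\langle\Phi_NW(t),W(t)\rangle$. Then $E_N(W)\leq F\leq E_{N/4}(W)$.

By the equation, $W$ is Lipschitz in time with values in $H^{-m}$. Since $\Phi_N$ maps $H^{-m}$ to $H^m$, the function $\langle\Phi_NW,W\rangle$ is Lipschitz, and
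\begin{equation}\label{lowenergy}
\frac12\frac d{dt}\langle\Phi_NW,W\rangle=-\langle(-\Delta)^\alpha W,\Phi_NW\rangle+\Pi_N.
\end{equation}
For \eqref{frac}, the flux is $\Pi_N=\mathcal T_N(u,u)$. For \eqref{hall}, the fields $z^\pm=u\pm B$ solve
\[
\dd_tz^\pm-\Delta z^\pm+\PP\div(z^\mp\otimes z^\pm)=\mp\curl\div(B\otimes B),
\]
so $\Pi_N=\frac12\mathcal T_N(z^-,z^+)+\frac12\mathcal T_N(z^+,z^-)+\mathcal H_N(B)$. The same formulas hold for the truncated systems, because the truncation fixes $\Phi_NW$. In every case Lemma \ref{flux} gives $|\Pi_N|\lesssim(1+hN)GE$ after time $t_*$.

Integrate \eqref{lowenergy} and subtract twice the result from \eqref{energyW}. The symbol $1-\varphi(\xi/N)$ is supported in $|\xi|\geq N/2$. We obtain
\[
F(t)+\mu\int_s^tF\leq F(s)+C(1+hN)GE\,(t-s)
\]
for every good time $s\geq t_*$ and all $t\geq s$. Apply Lemma \ref{gronwall}, use $F(s)\leq E$, and let $s$ decrease to $t_*$ through good times.
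\end{proof}

\begin{proof}[Proof of Proposition \ref{nested}]
Set $N_j=4^jN_0$ and $\theta=4^{-d-3}$. For $j\geq1$ let
\[
\theta_j=4^{-\alpha j}\theta,\qquad\mu_j=2(N_j/2)^{2\alpha},\qquad t_j=t_{j-1}+\mu_j^{-1}\log(2/\theta_j),
\]
with $t_0=0$. Let $\Theta_j=\theta_1\cdots\theta_j$ and $\Theta_0=1$. We claim that
\begin{equation}\label{induction}
E_{N_j}(W(t))\leq\Theta_jM^2\qquad\text{for all }t\geq t_j.
\end{equation}
For $j=0$ this is the energy inequality.

Suppose \eqref{induction} holds for all indices less than $j$, and let $t\geq t_{j-1}$. The set $\{0<|\xi|<N\}$ has measure $O(N^d)$ for every $N>0$, on $\mathbb Z^d$ as well as on $\Rd$. By the Cauchy-Schwarz inequality on each shell,
\[
G_{N_j}(W(t))\lesssim N_0^{1+\frac d2}M+\sum_{i=0}^{j-1}N_i^{1+\frac d2}\theta^{\frac i2}M=N_0^{1+\frac d2}M\Big(1+\sum_{i=0}^{j-1}2^{-i}\Big)\lesssim N_0^{1+\frac d2}M.
\]
Recall that $\alpha=1$ whenever $h=1$. It follows from \eqref{small} that
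\[
(1+hN_j)\mu_j^{-1}N_0^{1+\frac d2}M\lesssim4^{-\alpha j}\epsilon,
\]
with a constant independent of $j$. Lemma \ref{step} with $N=N_j$ and $t_*=t_{j-1}$ now gives, for $t\geq t_j$,
\[
E_{N_j}(W(t))\leq\Big(\frac{\theta_j}2+O(4^{-\alpha j}\epsilon)\Big)\Theta_{j-1}M^2\leq\Theta_jM^2,
\]
provided $\epsilon$ is small in terms of $d$ and $\alpha$. This proves \eqref{induction}.

Finally, $\Theta_j\leq4^{-\alpha j(j+1)/2}\leq2^{-\alpha j^2}$, and
\[
\sup_jt_j\lesssim N_0^{-2\alpha}\sum_{j\geq1}j4^{-2\alpha j}\lesssim N_0^{-2\alpha}.\qedhere
\]
\end{proof}

\section{A moving decomposition of the solution}\label{decomposition}

We return to a standard domain. Let $u$ be a Leray solution of \eqref{reg} on an interval containing $[0,1]$. For $0\leq t<1$ define
\begin{equation}\label{gain}
\mu(t)=\frac{d+4}{1-t}.
\end{equation}
We will write $u=v+w$, where $v$ solves
\begin{equation}\label{nudged}
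\dd_tv+\St v+\PP\div(Jv\otimes v)=f,\qquad f=\mu S(1/\mu)(u-v).
\end{equation}
The operator $S(1/\mu)$ acts as a cutoff to frequencies below $\mu^{1/2}$. The force $f$ removes these frequencies from $w$ at rate $\mu$. Viscosity removes the higher ones at least as quickly.

\begin{lem}\label{relative}
Let $v_0\in L^2_\sigma\cap L^q_\sigma$. There exist $\tau\in(0,1]$ and a mild solution $v\in C([0,\tau);L^2_\sigma\cap L^q_\sigma)$ of \eqref{nudged} with $v(0)=v_0$, such that $\|v(t)\|_2+\|v(t)\|_q$ is unbounded on $[0,\tau)$ if $\tau<1$. Moreover, $w=u-v$ satisfies
\begin{equation}\label{relenergy}
\|w(t)\|_2^2+\int_s^t\mu\|w\|_2^2\,dt'\leq\|w(s)\|_2^2+C_2\int_s^t\|v\|_q^{\frac83}\|w\|_2^2\,dt'
\end{equation}
for every good time $s<\tau$ and all $t\in[s,\tau)$. The constant $C_2$ depends only on $d$.
\end{lem}

\begin{proof}
Let $X=L^2_\sigma\cap L^q_\sigma$. On each compact subinterval of $[0,1)$, \eqref{semigroup} shows that $\mu S(1/\mu)$ maps $L^2_\sigma$ to $X$ with uniformly bounded norm. Also $J$ is bounded on $X$. By \eqref{bilinear}, the contraction mapping theorem solves
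\begin{equation}\label{duhamel}
v(t)=S(t)v_0+\int_0^tS(t-t')\big(f-\PP\div(Jv\otimes v)\big)(t')\,dt'
\end{equation}
in $C_tX$ for a short time. On each such subinterval, the time of existence is bounded below in terms of the norm of the data in $X$. This gives $\tau$ and $v$.

We work on a compact subinterval of $[0,\tau)$. Since $2\leq4\leq q$, both $Jv\otimes v$ and $f$ are in $L_t^\infty L_x^2$. By the linear theory, $v\in L^2_tV$ and $\dd_tv\in L_t^2V'$. Using $b(Jv,v,v)=0$, we have
\begin{equation}\label{venergy}
\frac12\frac d{dt}\|v\|_2^2=-\|\grad v\|_2^2+\langle f,v\rangle.
\end{equation}

Extend $v$ evenly across $t=0$ and mollify it in time. The mollifications are admissible in \eqref{weak}, since $V\cap L^q\subset V\cap L^d$. They converge to $v$ in $C_tX\cap L_t^2V$, and their time derivatives converge in $L_t^2V'$. By \eqref{trilinear} and $u\in L_t^\infty L_x^2\cap L_t^2V$, we may pass to the limit in \eqref{weak}. We then insert the equation for $\dd_tv$, tested against $u$. This shows that $\langle u,v\rangle$ is absolutely continuous, with
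\begin{equation}\label{cross}
\frac d{dt}\langle u,v\rangle=-2\langle\grad u,\grad v\rangle-b(Ju,u,v)+b(Jv,u,v)+\langle f,u\rangle.
\end{equation}
The two trilinear terms add up to $-b(Jw,u,v)$. This equals $-b(Jw,w,v)$, because $b(Jw,v,v)=0$.

Combining \eqref{energy}, \eqref{venergy}, and \eqref{cross}, we find for every good time $s$ that
\[
\|w(t)\|_2^2+2\int_s^t\Big(\|\grad w\|_2^2+\mu\langle S(1/\mu)w,w\rangle\Big)dt'\leq\|w(s)\|_2^2+2\int_s^tb(Jw,w,v)\,dt'.
\]
The operator $J$ is a contraction on $L^2_\sigma$ and on $V$. So \eqref{trilinear} and Young's inequality give
\[
2|b(Jw,w,v)|\leq\|\grad w\|_2^2+C_2\|v\|_q^{\frac83}\|w\|_2^2.
\]
Finally, $\lambda+\mu e^{-\lambda/\mu}\geq\mu$ for all $\lambda\geq0$. By the spectral theorem for $\St$,
\[
\|\grad w\|_2^2+\mu\langle S(1/\mu)w,w\rangle\geq\mu\|w\|_2^2.
\]
This proves \eqref{relenergy}.
\end{proof}

\section{Main propositions}\label{mainprop}

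We now show that $w$ vanishes at time $1$, and that it does so quickly enough for $v$ to remain regular. The two facts support each other. A bound on $v$ makes $w$ decay, and the decay of $w$ outweighs the growth of $\mu$ in the force acting on $v$.

\begin{prop}[Regularity from one scale at one time]\label{onescale}
There is an $\epsilon_0=\epsilon_0(\Omega)>0$ with the following property. Let $u$ be a Leray solution of \eqref{reg}, let $t_0$ be a good time, and let $r>0$. Suppose that $u(t_0)=v_0+w_0$, where $v_0\in L^2_\sigma\cap L^q_\sigma$, $w_0\in L^2_\sigma$, and
\[
\delta:=r^{1-\frac dq}\|v_0\|_q+r^{1-\frac d2}\|w_0\|_2\leq\epsilon_0.
\]
Then $\|u(t)\|_\infty\lesssim\delta r^{-1}$ for $t\in[t_0+r^2/2,t_0+r^2]$.
\end{prop}

\begin{proof}
We first prove that, if $\delta$ is small enough and $u$ is defined at time $t_0+r^2$, then
\begin{equation}\label{Lq}
\|u(t_0+r^2)\|_q\lesssim\delta r^{\frac dq-1}.
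\end{equation}
Translate and rescale so that $t_0=0$ and $r=1$. This changes $\Omega$ and $\eta$, but none of the constants in Sections \ref{prelim} and \ref{decomposition}. Let $v$, $w$, and $\tau$ be given by Lemma \ref{relative}, and set $Y(t)=\sup_{[0,t]}\|v\|_q$.

Let $\epsilon_1>0$ satisfy $C_2\epsilon_1^{8/3}\leq1$. Suppose that $Y(t)\leq\epsilon_1$ for some $t<\tau$. Since $\mu\geq2$, the last term of \eqref{relenergy} is at most half of the integral on the left. By Lemma \ref{gronwall} and \eqref{gain},
\begin{equation}\label{wdecay}
\|w(t')\|_2\leq\exp\Big(-\frac14\int_0^{t'}\mu\Big)\|w_0\|_2=(1-t')^{1+\frac d4}\|w_0\|_2\qquad\text{for }t'\leq t.
\end{equation}
Consequently, by \eqref{semigroup},
\[
\|f(t')\|_q\lesssim\mu(t')^{1+\frac d4}\|w(t')\|_2\lesssim\|w_0\|_2.
\]
Inserting this into \eqref{duhamel} and using \eqref{bilinear}, we obtain
\[
Y(t)\leq C_3\delta+C_3Y(t)^2
\]
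with $C_3\geq1$ independent of $\epsilon_1$.

Now fix $\epsilon_1$ so that also $C_3\epsilon_1\leq\frac12$, and assume $2C_3\delta<\epsilon_1$. We have shown that $Y(t)\leq\epsilon_1$ implies $Y(t)\leq2C_3\delta<\epsilon_1$. Since $Y$ is continuous and $Y(0)\leq\delta$, the bound $Y\leq2C_3\delta$ and the estimate \eqref{wdecay} hold on all of $[0,\tau)$. In addition, $\|v\|_2\leq\|u\|_2+\|w\|_2$ is bounded there. Hence $\tau=1$.

By \eqref{wdecay} and the weak continuity of $u$, the field $v(t)$ converges weakly in $L^2$ to $u(1)$ as $t\uparrow1$. Therefore $\|u(1)\|_q\leq2C_3\delta$, which is \eqref{Lq}.

To finish, again normalize $t_0=0$ and $r=1$, and fix $t\in[\frac12,1]$. Replacing $r$ by any $r'\in[\frac12,1]$ increases $\delta$ by a factor of at most $2^{d/2}$. So if $\epsilon_0$ is small, \eqref{Lq} gives $\|u(t')\|_q\lesssim\delta$ for all $t'\in[\frac14,t]$. On this interval $Ju\otimes u\in L_t^\infty L_x^2$. Thus $u$ is the energy solution of a linear Stokes problem and is given by Duhamel's formula. By \eqref{semigroup} and \eqref{bilinearinfty},
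\[
\|u(t)\|_\infty\lesssim\|u(\tfrac14)\|_q+\int_{\frac14}^t(t-t')^{-\frac34}\|u(t')\|_q^2\,dt'\lesssim\delta.\qedhere
\]
\end{proof}

To express this as a statement about concentrations, define the scale-invariant quantity
\[
\mathcal C(r,t)=r^{-d}\int_\Omega\min\big(|ru(t,x)|^2,|ru(t,x)|^q\big)\,dx.
\]
The following is a counterpart of \cite[Propositions 3.2 and 3.7]{pal} that is global in space and assumes no critical bound.

\begin{prop}[Backward propagation of concentrations]\label{backward}
There is an $\epsilon_*=\epsilon_*(\Omega)\in(0,1)$ with the following property. Let $u$ be a Leray solution of \eqref{ns}, let $t_0$ be a good time, and let $r>0$. If $\|u(t)\|_\infty>r^{-1}$ for some $t\in[t_0+r^2/2,t_0+r^2]$, then $\mathcal C(r,t_0)>\epsilon_*$.
\end{prop}

\begin{proof}
Suppose $\mathcal C(r,t_0)\leq\epsilon_*$. As in Calder\'on \cite{calderon}, split the data by height:
\[
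v_0=\PP\big(u(t_0)1_{\{r|u(t_0)|\leq1\}}\big),\qquad w_0=\PP\big(u(t_0)1_{\{r|u(t_0)|>1\}}\big).
\]
Since $\PP$ is bounded on $L^q$ and $L^2$, the quantity $\delta$ in Proposition \ref{onescale} satisfies $\delta\lesssim\epsilon_*^{1/q}+\epsilon_*^{1/2}$. If $\epsilon_*$ is small, that proposition gives $\|u(t)\|_\infty\leq r^{-1}$ on the whole interval.
\end{proof}

\section{Proof of Theorems \ref{main}--\ref{epochs}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{onescale} with $t_0=0$, $v_0=0$, $w_0=u_0$, and $r=t^{1/2}$. Then $\delta=t^{\frac12-\frac d4}\|u_0\|_2$. This is at most $\epsilon_0$ once $t\geq(\|u_0\|_2/\epsilon_0)^{4/(d-2)}$, and for such $t$ we get
\[
\|u(t)\|_\infty\lesssim\delta t^{-\frac12}=t^{-\frac d4}\|u_0\|_2.
\]
This is \eqref{mainbound}, and smoothness follows from the first classical fact in Section \ref{solutions}.

The same bound holds for the solutions of \eqref{reg}, uniformly in $\eta>0$. It passes to their weak limit as $\eta\to0$, which proves the last assertion.
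\end{proof}

\begin{proof}[Proof of Theorems \ref{fracthm} and \ref{hallthm}]
Let $M=\|W_0\|_2$. Given $t>0$, set $N_0=(C_1/t)^{1/(2\alpha)}$.

For \eqref{frac}, the exponent $1+\frac d2-2\alpha$ is positive. So \eqref{small} holds when $t\geq CM^{4\alpha/(d+2-4\alpha)}$ with $C$ large. For \eqref{hall}, condition \eqref{small} reads $(N_0^{1/2}+N_0^{3/2})M\leq\epsilon$, which holds when $t\geq C(M^4+M^{4/3})$.

For these $t$, Proposition \ref{nested} gives
\[
\|\grad^kW(t)\|_2^2\leq N_0^{2k}M^2+\sum_{j\geq0}(4^{j+1}N_0)^{2k}2^{-\alpha j^2}M^2\lesssim_kt^{-\frac k\alpha}M^2.
\]
The bound is uniform over the Fourier truncations, so it also holds for their weak limits. Smoothness in time then follows from the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epochs}]
For (i), let $t<T_*$ be a good time with $u(t)\in V$, and put $r^2=\frac43(T_*-t)$. Then $T_*$ lies in the interior of $[t+r^2/2,t+r^2]$, so $u$ is unbounded on this interval. By Proposition \ref{backward}, for every $2\leq p\leq q$,
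\[
\epsilon_*<\mathcal C(r,t)\leq r^{p-d}\|u(t)\|_p^p.
\]
Hence $\|u(t)\|_p\geq\epsilon_*^{1/2}r^{\frac dp-1}$, which is the first bound. The second follows by taking $p=\frac{2d}{d-2}$ and using the Sobolev inequality.

For (ii) we pigeonhole over scales, in the spirit of the four-dimensional case of \cite[Proposition 5.1]{pal}. By Fubini's theorem and the substitution $\lambda=r|u(t_0,x)|$,
\[
\int_0^\infty\mathcal C(r,t_0)\frac{dr}r=\|u(t_0)\|_d^d\int_0^\infty\min(\lambda^2,\lambda^q)\lambda^{-d}\frac{d\lambda}\lambda=\Big(\frac1{q-d}+\frac1{d-2}\Big)\|u(t_0)\|_d^d\leq2A^d.
\]
So there is an $r\in[e^{-2A^d/\epsilon_*}R,R]$ with $\mathcal C(r,t_0)\leq\epsilon_*$. Proposition \ref{backward} gives $|u|\leq r^{-1}$ on $[t_0+r^2/2,t_0+r^2]\times\Omega$.
\end{proof}

\end{document}
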